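\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\PP{\mathbb P}
\newcommand\DD{\mathbb D}
\newcommand\JJ{\mathbb J}
\newcommand\EE{\mathbb E}
\newcommand\LL{\mathbb L}
\newcommand\cO{\mathcal O}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\oo{\mathsf o}
\newcommand\vir{\mathrm{vir}}
\newcommand\red{\mathrm{red}}
\newcommand\vd{\mathrm{vd}}
\newcommand\dR{\mathrm{dR}}
\newcommand\Fil{\mathrm{Fil}}
\newcommand\gr{\mathrm{gr}}
\newcommand\At{\mathrm{At}}
\newcommand\ob{\mathrm{ob}}
\newcommand\ch{\mathrm{ch}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Pic{\operatorname{Pic}}
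\newcommand\sqe{\sqrt{e}}
\newcommand\sqz[1]{\sqrt{0}^{\,!}_{#1}}
\newcommand\To{\longrightarrow}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[Virtual cycles on fourfolds in characteristic $p$]{Virtual cycles on Calabi-Yau fourfolds\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Oh-Thomas virtual cycles for moduli of sheaves on a Calabi-Yau fourfold in odd characteristic $p$, whenever the volume form lifts to crystalline cohomology. An example with $p=3$ shows that the construction can fail without this hypothesis. The main point is the isotropy of the normal cone. We prove it by identifying the quadratic form on the cone with the leading term of a crystalline period.

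For a fourfold over the Witt vectors with $p\ge5$, we show that the cycle is the specialisation of the one in characteristic zero when this period vanishes. We also construct reduced cycles, whose non-vanishing implies the $p$-adic variational Hodge conjecture for the second Chern character.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Counting sheaves in characteristic $p$}
Borisov-Joyce \cite{BJ} and Oh-Thomas \cite{OT} constructed virtual cycles for moduli spaces of sheaves on a complex Calabi-Yau fourfold. The virtual cycle of a perfect obstruction theory \cite{BF} exists over any field, but their constructions rest on the Darboux theorem \cite{BBJ} for shifted symplectic structures \cite{PTVV}, which is a theorem in characteristic zero. This leaves open whether sheaves on a fourfold can be counted in characteristic $p$, and whether such counts survive reduction modulo $p$.

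Let $k$ be an algebraically closed field of characteristic $p>2$, with Witt ring $W$, and put $K=W[1/p]$. A \emph{Calabi-Yau fourfold} over a base $B$ is a smooth projective $X\to B$ with geometrically connected fibres of dimension $4$, together with a nowhere vanishing relative $4$-form $\Omega$. Over $k$, we call $\Omega$ \emph{crystalline} if its de Rham class lifts to the crystalline cohomology group $H^4(X/W)$. This holds whenever $(X,\Omega)$ lifts to $W$, for instance for every smooth Calabi-Yau complete intersection in projective space. It also holds if $H^4(X/W)$ is torsion free, or if $H^3(X,\cO_X)=0$ and $X$ has finite height; see Appendix \ref{app}.

Chow groups have coefficients in $\Z[\frac12]$ throughout.

\begin{thm*}[Theorem \ref{main1}]
Let $M$ be a quasi-projective moduli space of stable sheaves, or of simple perfect complexes $F$, on a Calabi-Yau fourfold $X$ over $k$. Suppose that
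\begin{itemize}
\item $\Omega$ is crystalline,
\item $M$ is oriented,
\item $\vd=2-\chi(F,F)$ is even.
\end{itemize}
Then the intrinsic normal cone of $M$ is isotropic, and it defines a virtual cycle
\[
[M]^{\vir}\ \in\ A_{\vd/2}(M).
\]
\end{thm*}

Isotropy needs only the first hypothesis. If $M$ is not orientable, the theorem applies to its orientation double cover.

\subsection*{Local model}
Over $\C$, the space $M$ is locally the zero locus of a section $s$ of an orthogonal bundle $(E,q)$ with $q(s,s)=0$. The normal cone is the limit of the graphs of $s/\lambda$ as $\lambda\to0$. It therefore lies in the null cone of $q$, which is what one needs to apply the square root Gysin map.

The closedness of the symplectic form gives the equation $d\,q(s,s)=0$. In characteristic $p$ this is too weak. The section
\[
s=(x^p,y^p)
\]
of the hyperbolic plane over $\A^2$ satisfies it, but its normal cone is the whole plane. Sheaves do show this behaviour. In Section \ref{sec:ex} we give a Calabi-Yau fourfold in characteristic $3$ whose Picard scheme has a non-isotropic cone.

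\subsection*{Periods}
Instead of looking for a local model, we test the cone along arcs. Let $R$ be a complete discrete valuation ring with uniformiser $\pi$ and residue field $k$. A family $F$ over $R/\pi^n$ with central fibre $F_0$ has an obstruction
\[
\oo\in\Ext^2(F_0,F_0)
\]
to extending over $R/\pi^{n+1}$. Up to scalars, these classes are the points of the normal cone. The quadratic form is $q(\oo)=\int\tr(\oo\circ\oo)\,\Omega$. We compare it with the \emph{period} $\langle\alpha,F_0\rangle=\int\alpha\cup\ch_2(F_0)\in W$, where $\alpha$ is a crystalline lift of $\Omega$.

\begin{thm*}[Theorem \ref{thm:period}]
Suppose either that $R=k[[\pi]]$, or that $X$ is defined over $W$, $\alpha=[\Omega]$, $p\ge5$ and $p\notin(\pi^{n+1})$. Then in $R$ we have
\[
\langle\alpha,F_0\rangle\ \equiv\ \pm\tfrac12\,q(\oo)\,\pi^{2n}\pmod{\pi^{2n+1}}.
\]
\end{thm*}

So the period lies in the square of the ideal $(\pi^n)$, and $q(\oo)$ is its leading term. If $R=k[[\pi]]$, the left-hand side is a constant, and $q(\oo)$ must vanish. The lift $\alpha$ lets us compute in a ring without $p$-torsion, where a function with zero derivative is constant.

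\subsection*{Specialisation}
In mixed characteristic the same congruence compares the two fibres of the moduli space.

\begin{thm*}[Theorem \ref{main2}]
Let $p\ge5$, and let $M$ be an oriented moduli space, with $\vd$ even, on a Calabi-Yau fourfold over $W$. Suppose that $\langle\Omega,F\rangle=0$ for all $[F]\in M(k)$. Then the specialisation map $A_*(M_K)\to A_*(M_k)$ takes the Oh-Thomas cycle $[M_K]^{\vir}$ to $[M_k]^{\vir}$.
\end{thm*}

The period vanishes if $\ch_2(F)$ lies in the first step $\Fil^1$ of the Hodge filtration. This is automatic for sheaves of dimension at most one and for ideal sheaves of points and curves. When $M$ is projective over $W$, the integrals of Chern classes of perfect complexes on $M$ therefore agree on the two fibres.

\subsection*{Lifting cycles}
The $p$-adic variational Hodge conjecture of Fontaine-Messing \cite[Conjecture 1.2]{BEK} predicts that an algebraic class on $X_k$ comes from an algebraic class on $X$ as soon as it lies in the expected step of the Hodge filtration. Virtual cycles give a criterion for this.

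\begin{thm*}[Theorem \ref{main3}]
Let $p\ge5$, and let $X$ be a Calabi-Yau fourfold over $W$ with torsion free Hodge cohomology. Let $M$ be an oriented moduli space whose $k$-points all have the same $\ch_2=\gamma\in\Fil^2H^4_{\dR}(X/W)$. Then $M_k$ has a reduced virtual cycle. If it is non-zero, then $\gamma$ is the second Chern character of a class in $K_0(X)\otimes\Q$.
\end{thm*}

We do not treat $p=2$, and we do not know whether the last two theorems hold for $p=3$.

\subsection*{Other works}
Once the cone is known to be isotropic, our construction follows Oh-Thomas \cite{OT}, with the blowup description of their Gysin map due to Kiem-Park \cite{KP}. These papers work over $\C$, so we give the proofs we need. Bae-Kool-Park \cite{BKP} constructed reduced cycles over $\C$, and Theorem \ref{main3} is a $p$-adic analogue of their criterion \cite[Theorem 1.13]{BKP} for the variational Hodge conjecture.

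In characteristic zero, the role of the $(0,4)$ part of $\ch_2$ for isotropy in families is explained in \cite[Remark 5.2]{BKP}, following a suggestion of Thomas. The description of the quadratic form on a relative normal cone as the leading term of a function in the square of the defining ideal is found in Park \cite{Pa} and Choa-Oh \cite[Section 4.2]{CO}. Both use shifted symplectic geometry over $\C$.

Linear constraints on obstructions coming from the Chern character go back to Bloch \cite{Bl} and Buchweitz-Flenner \cite{BuF}. See Pridham \cite{Pr} for the general case in characteristic zero, and Rienks \cite{Ri} for mixed characteristic. Theorem \ref{thm:period} adds the quadratic term. Divided power rings serve a similar purpose in the $T^1$-lifting theorems of Schr\"oer \cite{Sc} and Ekedahl and Shepherd-Barron \cite{ES}.

Fu \cite{Fu} has proved a Darboux theorem in characteristic $p>2$ for $(-1)$-shifted symplectic forms that lift to infinitesimal cohomology. Fourfolds require the shift $-2$, and our argument uses no Darboux theorem.

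\section{Crystalline periods}\label{sec:periods}

\subsection{Periods}
A \emph{PD ring} $(D,J)$ is a ring $D$ in which $p$ is nilpotent, with an ideal $J$ carrying divided powers $x^{[j]}$. We write $J^{[r]}$ for the divided power filtration. For $Y$ smooth and projective over $D/J$, we write $H^*(Y/D)$ for crystalline cohomology. We use the following standard results.
\begin{itemize}
\item If $Y$ has a smooth lift $Y_D$, then $H^*(Y/D)=H^*_{\dR}(Y_D/D)$, functorially \cite[\S7]{BO}.
\item The complex $R\Gamma(Y/D)$ commutes with derived base change along morphisms of PD rings \cite[Theorem 7.8]{BO}.
\item Vector bundles have Chern classes $c_i\in H^{2i}(Y/D)$. They satisfy the Whitney formula, are functorial in $(Y,D,J)$, and are the de Rham Chern classes when $J=0$ \cite{BI}.
\end{itemize}
Since $p$ is odd, $\ch_2=\frac12c_1^2-c_2$ is defined. It is additive, so it extends to perfect complexes.

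Let $X$ be a smooth connected projective fourfold over $k$, and let $A$ be a $k$-algebra. A \emph{thickening} of $A$ is a PD ring $(D,J)$ with $D/J=A$, together with a PD morphism $(W/p^m,(p))\to(D,J)$ lifting $k\to A$, for some $m$. By base change, the trace $H^8(X/W)\cong W$ of \cite{Be} induces an isomorphism $\int:H^8(X_A/D)\to D$. For $\alpha\in H^4(X/W)$ and a perfect complex $F$ on $X_A$, put
\[
\langle\alpha,F\rangle_D\ :=\ \int\alpha\cup\ch_2(F)\ \in\ D .
\]
This is functorial for morphisms of thickenings. For $A=k$, the limit over $D=W/p^m$ is the period $\langle\alpha,F\rangle\in W$.

\begin{prop}\label{prop:const}
Let $A=k[t]/t^n$, and let $F_0$ be the restriction of $F$ to $t=0$. For every thickening $D$ of $A$, the element $\langle\alpha,F\rangle_D$ is the image of $\langle\alpha,F_0\rangle\in W$.
\end{prop}

\begin{proof}
Let $\DD\subset K[t]$ be the free $W$-module with basis
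\[
e_i=t^i/\lfloor i/n\rfloor!,\qquad i\ge0 .
\]
It is the ring obtained from $W[t]$ by adjoining the divided powers of $t^n$. The ideal $\JJ=(p,\,e_i:i\ge n)$ has divided powers, and $\DD/\JJ=A$. So $\DD_m=\DD/p^m$ is a thickening of $A$. Any thickening $D$ receives a morphism from some $\DD_m$, obtained by lifting $t$. Hence it suffices to treat
\[
f_m:=\langle\alpha,F\rangle_{\DD_m}=\sum_i a_{i,m}e_i .
\]

The ring $\DD$ is stable under $d/dt$. Indeed $e_i'=c_ie_{i-1}$ for $i>0$, where $c_i=n$ if $n\mid i$ and $c_i=i$ otherwise. Consider $\DD[\epsilon]$ with $\epsilon^2=0$. Its ideal $\JJ+\epsilon\DD$ has divided powers, because $(x+\epsilon y)^{[j]}=x^{[j]}+\epsilon yx^{[j-1]}$. The two maps
\[
\DD\To\DD[\epsilon],\qquad g\mapsto g\quad\text{and}\quad g\mapsto g+\epsilon g',
\]
are PD morphisms, since the rings are torsion free. Both induce the identity on $A$. Modulo $p^m$, both therefore send $f_m$ to $\langle\alpha,F\rangle_{\DD_m[\epsilon]}$. This gives $f_m'=0$, that is, $c_ia_{i,m}=0$ for $i>0$.

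The $f_m$ are compatible as $m$ varies, so the $a_{i,m}$ are the reductions of elements $a_i\in W$. For $i>0$ we get $c_ia_i=0$, and hence $a_i=0$. Finally, the PD morphism $t\mapsto0$ shows that $a_0=\langle\alpha,F_0\rangle$.
\end{proof}

\subsection{Leading term}
Let $(D,J)$ be a noetherian PD ring with $J^{[3]}=0$, so that $J^{[2]}=J^2$. Put $A=D/J$, and assume that $J/J^2$ is free over $A$. Let $Y_D$ be smooth and projective over $D$, with reduction $Y$ over $A$. Filter its de Rham complex by
\[
\Fil^r=\big\{J^{[r]}\cO\to J^{[r-1]}\Omega^1\to J^{[r-2]}\Omega^2\to\cdots\big\}.
\]
The differential is $D$-linear, so it vanishes on the graded pieces. Thus
\begin{align*}
\gr^1&=(J/J^2\otimes\cO_Y)\ \oplus\ \Omega^1_Y[-1],\\
\gr^2&=(J^2\otimes\cO_Y)\ \oplus\ (J/J^2\otimes\Omega^1_Y)[-1]\ \oplus\ \Omega^2_Y[-2].
\end{align*}
A perfect complex $F$ on $Y$ has an Atiyah class $\At\in\Ext^1(F,F\otimes\Omega^1_Y)$. It also has an obstruction $\ob\in\Ext^2(F,F\otimes J/J^2)$ to extending over $D/J^2$. We form $\ob^2$ using the product $J/J^2\otimes J/J^2\to J^2$.

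\begin{prop}\label{prop:lead}
The class $\ch_2(F)\in H^4_{\dR}(Y_D/D)$ lifts to a class in $H^4(\Fil^2)$ whose three components in $H^4(\gr^2)$ are, up to universal signs,
\[
\tfrac12\tr(\ob^2),\qquad\tr(\ob\circ\At),\qquad\tfrac12\tr(\At^2).
\]
\end{prop}

\begin{proof}
Represent $F$ by a bounded complex of vector bundles $F^i$. To compute $\ob$ and $\At$, one chooses local extensions of the $F^i$ and local connections on them. The resulting \v Cech cocycles take values in endomorphisms of $F^\bullet$ of non-negative degree, and their degree zero parts are the cocycles of the $F^i$. The trace of a product sees only these parts. So all the classes in the statement are alternating sums over $i$, and we may assume that $F$ is a vector bundle.

A twist of $F$ by a very ample line bundle is globally generated. Hence $F=\phi^*U$ for a morphism $\phi:Y\to G$ and a bundle $U$ on $G$, where $G$ is the product of a Grassmannian and a projective space over $D$. The de Rham class $\ch_2(U)$ lifts to a class $\xi\in H^4(G,\Omega_G^{\ge2})$ with leading term $\pm\frac12\tr\At(U)^2$. We pull $\xi$ back along $\phi$.

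Let $\cD$ be the PD envelope of the graph $Y\subset Y_D\times_DG$, compatible with $J$, and let $\cK$ be its PD ideal. Put $\cA=\cD\otimes\Omega^\bullet_{Y_D\times G}$, filtered by $\cK^{[r-\bullet]}\Omega^\bullet$. The projections give maps of filtered differential graded algebras
\[
\Omega^\bullet_{Y_D}\ \To\ \cA\ \longleftarrow\ \phi^{-1}\Omega^\bullet_G ,
\]
where $\Omega^\bullet_G$ has its Hodge filtration. The first is a filtered quasi-isomorphism, and the second computes $\phi^*$ on crystalline cohomology \cite[Theorems 7.1 and 7.2]{BO}. So $\phi^*\xi\in H^4(\Fil^2)$ lifts $\ch_2(F)$. The induced maps of associated graded algebras are $\cO_Y$-linear and multiplicative. It is therefore enough to compute the morphism
\begin{equation}\label{gr1}
\phi^*\Omega^1_G[-1]\ \To\ \gr^1\cA\ \simeq\ (J/J^2\otimes\cO_Y)\oplus\Omega^1_Y[-1].
\end{equation}

Choose local extensions $\phi_i$ of $\phi$ to $Y_D$. For a local function $g$ on $G$, the element $g-\phi_i^*g$ lies in $\cK$. In $\gr^1\cA$ its differential is $dg-d(\phi^*g)$. On overlaps, these primitives differ by
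\[
\phi_j^*g-\phi_i^*g\ \in\ J/J^2\otimes\cO_Y .
\]
This is the \v Cech cocycle of the obstruction $o(\phi)\in H^1(Y,\phi^*T_G\otimes J/J^2)$ to extending $\phi$. Hence \eqref{gr1} is $(\pm o(\phi),d\phi)$.

The map $d\phi$ takes $\phi^*\At(U)$ to $\At(F)$. Gluing the local extensions $\phi_i^*U$ by means of local connections on $U$ shows that $o(\phi)$ takes $\phi^*\At(U)$ to $\pm\ob(F)$; cf.\ \cite[IV.3.1]{Il}. By multiplicativity, the image of $\xi$ in $H^4(\gr^2)$ is $\pm\frac12\tr\big((\pm\ob+\At)^2\big)$.
\end{proof}

\subsection{Obstructions along arcs}
Let $X$ be a Calabi-Yau fourfold over $B$, where either $B=k$, or $B=W$ and $p\ge5$. In both cases we have a map $H^4(X_k/W)\to H^4_{\dR}(X/B)$, which is an isomorphism if $B=W$.

An \emph{arc} consists of
\begin{itemize}
\item a complete discrete valuation ring $R$ over $B$, with residue field $k$ and uniformiser $\pi$,
\item an integer $n\ge1$ and a perfect complex $F$ on $X_{R/\pi^n}$.
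\end{itemize}
We write $F_0$ for the central fibre, and $\oo\,\pi^n$ for the obstruction to extending $F$ over $R/\pi^{n+1}$, where $\oo\in\Ext^2(F_0,F_0)$. If $p\in(\pi^{n+1})$, then $R/\pi^{n+1}=k[\pi]/\pi^{n+1}$, and we can replace $R$ by $k[[\pi]]$ without changing $\oo$. So we always assume that
\[
R=k[[\pi]]\qquad\text{or}\qquad p\notin(\pi^{n+1}).
\]
On $\Ext^2(F_0,F_0)$ we have the Serre pairing $q(x,y)=\int\tr(x\circ y)\,\Omega$, and we put $q(x)=q(x,x)$. A class $v\in H^1(X,T_X)$ gives an element $\iota_v\At\in\Ext^2(F_0,F_0)$.

\begin{thm}\label{thm:period}
Let $\alpha,\beta\in H^4(X_k/W)$.
\begin{enumerate}
\item If $\alpha$ maps to the class of $\Omega$ in $H^4_{\dR}(X/B)$, then
\[
\langle\alpha,F_0\rangle\equiv\pm\tfrac12\,q(\oo)\,\pi^{2n}\pmod{\pi^{2n+1}}.
\]
\item If the image of $\beta$ comes from a class in $H^4(X,\Omega_X^{\ge3})$ with leading term $\iota_v\Omega\in H^1(X,\Omega_X^3)$, then
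\[
\langle\beta,F_0\rangle\equiv\pm\,q(\oo,\iota_v\At)\,\pi^{n}\pmod{\pi^{n+1}}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $D=R/\pi^{2n+1}$ and $J=\pi^nD$. Then $J^3=0$, the module $J/J^2$ is free of rank one over $D/J$, and $J^2=k\pi^{2n}$. We first give $J$ divided powers with $J^{[3]}=0$.

If $R=k[[\pi]]$, take $x^{[2]}=x^2/2$ and $x^{[j]}=0$ for $j\ge3$. Otherwise the valuation $e$ of $p$ satisfies $e\le n$, so $J\subset pD$. For $x\in\pi^nR$, the valuation of $x^j/j!$ is at least
\[
n\big(j-v_p(j!)\big)\ \ge\ n\min(j,3),
\]
because $p\ge5$. So the divided powers of $pD$ restrict to $J$, and $J^{[3]}=0$.

Put $J'=J+pD$, which equals $J$ in the first case and $pD$ in the second. Then $(D,J')$ is a thickening of $k[t]/t^n$ or of $k[t]/t^e$, respectively. The PD morphism $(D,J)\to(D,J')$ induces the identity on $H^*_{\dR}(X_D/D)$ and preserves $\ch_2$. Proposition \ref{prop:const} therefore gives
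\begin{equation}\label{eq:const}
\int_{X_D}\alpha\cup\ch_2(F)=\langle\alpha,F_0\rangle\quad\text{in }D,
\end{equation}
and likewise for $\beta$.

We now compute the left-hand side from Proposition \ref{prop:lead}. Multiplication by $\Omega$ maps $\Fil^2$ to $J^2\Omega^4[-4]$, through the first component of $\gr^2$. So \eqref{eq:const} equals
\[
\pm\tfrac12\int\tr(\ob^2)\,\Omega\ \in\ J^2=k\pi^{2n}.
\]
The reduction of $\ob$ along $J/J^2\to(\pi^n)/(\pi^{n+1})$ is $\oo\,\pi^n$, which proves (1).

Multiplication maps $\Omega^{\ge3}\otimes\Fil^2$ to $\{J^2\Omega^3\to J\Omega^4\}$. Modulo $J^2$, it sees only the leading term of $\beta$ and the second component of $\gr^2$. Thus
\[
\langle\beta,F_0\rangle\equiv\pm\int\tr(\ob\circ\At)\wedge\iota_v\Omega\pmod{J^2}.
\]
For a $1$-form $\eta$ and a vector field $u$ we have $\eta\wedge\iota_u\Omega=\eta(u)\Omega$. Reducing modulo $\pi^{n+1}$ gives (2).
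\end{proof}

\begin{cor}\label{cor:arc}
The obstruction class of an arc has the following properties.
\begin{enumerate}
\item If $B=k$ and $\Omega$ is crystalline, then $q(\oo)=0$.
\item If $B=W$ and $\langle\Omega,F_0\rangle=0$, then $q(\oo)=0$.
\item If $B=W$, the groups $H^j(X,\Omega_X^i)$ are torsion free, and $\ch_2(F_0)\in\Fil^2H^4_{\dR}(X/W)$, then $q(\oo)=0$ and $q(\oo,\iota_v\At)=0$ for all $v\in H^1(X_k,T_{X_k})$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), the image of $\langle\alpha,F_0\rangle$ in $k[[\pi]]$ is a constant, so its coefficient of $\pi^{2n}$ vanishes. Part (2) is immediate.

In (3), torsion freeness lets us lift $v$ to $H^1(X,T_X)\cong H^1(X,\Omega^3_X)$. The Hodge to de Rham spectral sequence degenerates over $K$, hence over $W$. So $\iota_v\Omega$ is the leading term of some $\beta\in\Fil^3$. Since $\Fil^5H^8_{\dR}=0$, both $\langle\Omega,F_0\rangle$ and $\langle\beta,F_0\rangle$ vanish.
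\end{proof}

\section{Square root Gysin map}\label{sec:gysin}

Let $Y$ be of finite type over a field of characteristic not $2$, and let $(E,q)$ be an oriented orthogonal bundle of rank $2m$ on $Y$. We follow the conventions of \cite[Section 2]{OT}. An orientation is a trivialisation of $\det E$ compatible with $q$, and it singles out one of the two families of maximal isotropic subspaces as \emph{positive}. For an isotropic subbundle $N\subset E$, we orient $N^\perp/N$ so that $\Lambda/N$ is positive when $\Lambda$ is.

Edidin-Graham \cite{EG} define an operator $\sqe(E):A_*(Y)\to A_{*-m}(Y)$, over any such field. One pulls back to the isotropic flag bundle, multiplies by the top Chern class of the positive tautological bundle and by a universal polynomial in Chern classes, and pushes forward. By \cite[Theorem 1(c)]{EG} it equals $c_m(\Lambda)$ for any positive maximal isotropic subbundle $\Lambda$. Pulling back to the flag bundle of $N^\perp/N$ then gives
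\begin{equation}\label{eq:red}
\sqe(E)=c_{\rk N}(N)\,\sqe(N^\perp/N).
\end{equation}

Let $\cQ\subset E$ be the null cone, and let $\rho:Q\to Y$ be its projectivisation. Write $L$ for the tautological line bundle on $Q$, and $b:L\to\cQ$ for the natural map. For any vector bundle $N$, let $\mathrm{pr}_N$ denote its projection. Following \cite[Section 4]{KP}, we define $\sqz E:A_*(\cQ)\to A_{*-m}(Y)$ by
\begin{equation}\label{eq:gysin}
\sqz E\big(0_*\alpha+b_*\mathrm{pr}_L^*\beta\big)\ :=\ \sqe(E)\,\alpha+\rho_*\big(\sqe(L^\perp/L)\,\beta\big),
\end{equation}
for $\alpha\in A_*(Y)$ and $\beta\in A_*(Q)$. Over $\C$ this is the map of Oh-Thomas, by \cite[Section 5]{KP}.

\begin{lem}\label{lem:gysin}
The map \eqref{eq:gysin} is well defined, and has the following properties.
\begin{enumerate}
\item It commutes with proper pushforward, flat pullback and intersection with Cartier divisors in $Y$. If $(Y,E)$ is defined over $W$, it commutes with the specialisation map $\sigma$ from the generic to the special fibre.
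\item For an isotropic subbundle $N$, we have $\sqz E(\mathrm{pr}_N^*\alpha)=\sqe(N^\perp/N)\,\alpha$.
\item Let $H$ be a vector bundle, and orient $H\oplus H^*$ so that $H$ is positive. For $C\subset\cQ$ we have $\sqz{E\oplus H\oplus H^*}[C\times_YH]=\sqz E[C]$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $b$ is proper, and is an isomorphism away from the zero section. By \cite[Example 1.8.1]{Ful}, $A_*(\cQ)$ is the quotient of $A_*(Y)\oplus A_*(Q)$ by the pairs $(\rho_*\delta,-c_1(L)\delta)$. These pairs map to zero by \eqref{eq:red}, so \eqref{eq:gysin} is well defined.

Both sides of \eqref{eq:gysin} are built from proper pushforwards, flat pullbacks and Chern classes. These commute with the operations in (1); see \cite[\S20.3]{Ful} for $\sigma$. This proves (1).

For (2) we may assume $r=\rk N>0$. Then $\mathrm{pr}_N^*\alpha=b_*\mathrm{pr}_L^*\beta$, where $\beta$ is the pullback of $\alpha$ to $\PP(N)\subset Q$. On $\PP(N)$, formula \eqref{eq:red} gives $\sqe(L^\perp/L)=c_{r-1}(N/L)\,\sqe(N^\perp/N)$. The class $c_{r-1}(N/L)$ has degree one on the fibres, and (2) follows.

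Both sides of (3) extend to homomorphisms on $A_*(\cQ)$ that commute with proper pushforward in $Y$. It suffices to compare them on classes $\mathrm{pr}_N^*\alpha$ with $N$ of rank $0$ or $1$. There they agree by (2), since $N\oplus H$ and $N$ have the same reduction.
\end{proof}

\section{Virtual cycle}

\subsection{Normal form}\label{sec:normal}
Let $X$ be a Calabi-Yau fourfold over a noetherian $\Z[\frac12]$-algebra $B$. Simple perfect complexes without negative self-extensions on the fibres of $X$ form an algebraic space \cite{In,Li}. By a \emph{moduli space} we mean a quasi-projective $B$-scheme $M$, \'etale over this algebraic space, on which $\vd=2-\chi(F,F)$ is constant. Moduli of stable sheaves are examples \cite{La}.

Let $\cF$ be the universal complex, which may be twisted. Remove the identity and its Serre dual from $R\mathrm{pr}_{M*}R\mathcal{H}om(\cF,\cF)[2]$. We obtain a perfect complex $\EE$ of amplitude $[-1,1]$, whose fibres have cohomology $\Ext^1$, $\Ext^2$ and $\Ext^3$. Serre duality gives a non-degenerate symmetric pairing $\EE\otimes\EE\to\cO_M$.

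The derived stack of perfect complexes exists over any ring \cite{TV}. As in \cite[Section 4]{OT}, its cotangent complex induces an obstruction theory
\begin{equation}\label{eq:ot}
\EE^\vee[1]\To\tau^{\ge-1}\LL_{M/B}.
\end{equation}
This commutes with base change, and its obstruction classes are the usual ones for complexes \cite{HT,Li}. An \emph{orientation} of $M$ is a trivialisation of $\det\EE$ compatible with the pairing \cite[Equation (59)]{OT}.

By Jouanolou's device \cite{Jo}, there is a torsor $Z\to M$ under a vector bundle such that $Z$ is affine. Over a field, pullback to $Z$ is an isomorphism on Chow groups.

On $Z$, represent $\EE$ by a complex of vector bundles $P^{-1}\to P^0\to P^1$, with differential $d$. Since $2$ is invertible, the pairing is represented by a symmetric chain map $\theta$. It consists of a symmetric form $\theta_0$ on $P^0$ and a map $\theta_1:P^{-1}\to T:=(P^1)^*$, with $\theta_0(du,x)=\theta_1(u)(dx)$. Put
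\[
E:=\operatorname{coker}\big(P^{-1}\xrightarrow{(d,-\theta_1)}P^0\oplus T\big),\qquad q(x,\xi):=\theta_0(x,x)+2\xi(dx).
\]
The mapping cone of $\theta:P^\bullet\to(P^\bullet)^\vee$ is the exact complex
\[
0\to P^{-1}\to P^0\oplus T\xrightarrow{\ q\ }(P^0\oplus T)^*\to(P^{-1})^*\to0 .
\]
So $E$ is a vector bundle, and $q$ is non-degenerate on it. Let $a:T\to E$ be the natural map. Then $P^\bullet$ maps by an isometric quasi-isomorphism to
\begin{equation}\label{eq:normal}
\big\{T\xrightarrow{\ a\ }E\xrightarrow{\ a^*\ }T^*\big\},
\end{equation}
which we call a \emph{normal form}; cf.\ \cite[Proposition 4.1]{OT}. We have $2\rk T-\rk E=\vd$. An orientation of $M$ orients $E$, using the orientation of $T\oplus T^*$ in which $T$ is positive.

\subsection{Isotropy}
By \eqref{eq:ot} and \cite{BF}, the intrinsic normal cone pulls back to a cone
\[
C\ \subset\ \ker a^*\ \subset\ E .
\]
Explicitly, embed $M$ in a smooth $B$-scheme $S$, with ideal $I$. On $Z$, the morphism \eqref{eq:ot} is represented by a chain map to $\{I/I^2\to\Omega_S|_M\}$, and
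\begin{equation}\label{eq:cone}
C=\big(C_{M/S}|_Z\times_ZT\big)/\,T_S .
\end{equation}
A point $c\in C$ over $[F_0]\in M$ has a class in $\ker a^*/\operatorname{im}a=\Ext^2(F_0,F_0)$, and $q(c)$ is the Serre form of this class. We call $C$ \emph{isotropic} if $q$ vanishes at all of its points.

The next lemma is \cite[Proposition 4.7]{BF}, extended to mixed characteristic.

\begin{lem}\label{lem:arc}
Let $B=k$ or $W$, and let $[F_0]\in M(k)$. Up to scalars, the classes of the $k$-points of $C$ over $[F_0]$ are the obstruction classes of the arcs in $M$ through $[F_0]$.
\end{lem}

\begin{proof}
By \eqref{eq:cone}, it suffices to consider points of $C_{M/S}$. A map $\Spec R/\pi^n\to M$ extends to a map $\Spec R\to S$, with $IR\subset(\pi^n)$. Its obstruction class is the image of the induced map $I/I^2\to(\pi^n)/(\pi^{n+1})$. This is a point of $C_{M/S}$, because it extends to a ring homomorphism
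\[
\bigoplus_jI^j/I^{j+1}\To\bigoplus_j(\pi^{nj})/(\pi^{nj+1}).
\]

Conversely, a non-zero point $c$ of $C_{M/S}$ gives a point $y$ on the exceptional divisor of the blowup of $S$ along $M$. This divisor is Cartier, so the complete local ring of the blowup at $y$ has a one-dimensional integral quotient in which its equation is non-zero. Let $R$ be the normalisation of this quotient. Then $IR=(\pi^n)$ for some $n\ge1$, and $I/I^2\to(\pi^n)/(\pi^{n+1})$ is a non-zero multiple of $c$.
\end{proof}

\begin{prop}\label{prop:iso}
The cone $C$ is isotropic if $B=k$ and $\Omega$ is crystalline. It is also isotropic if $B$ is a field of characteristic zero.
\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lem:arc} and Corollary \ref{cor:arc}(1).

The second is due to Oh-Thomas \cite[Proposition 4.3]{OT}, and it also follows from the first. All the data descend to a smooth $\Z[\frac12]$-algebra $B_0\subset B$. By generic flatness of $\bigoplus I^j/I^{j+1}$, we may localise $B_0$ so that the formation of $C$ commutes with base change. Every $\overline{\mathbb F}_p$-point of $B_0$ lifts to the Witt vectors, so the volume form of its fibre is crystalline. Hence $q$ vanishes at all closed points of the cone over $B_0$, and these are dense.
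\end{proof}

\subsection{Independence of choices}
Let $B$ be a field, and suppose that $M$ is oriented, $\vd$ is even and $C$ is isotropic. The cone has pure dimension $\rk T+\dim(Z/M)$.

\begin{defn}
The \emph{virtual cycle} $[M]^{\vir}\in A_{\vd/2}(M)$ is the class whose pullback to $Z$ is $\sqz E[C]$.
\end{defn}

Over $\C$ this is the Oh-Thomas cycle.

\begin{lem}\label{lem:indep}
The virtual cycle is independent of $Z$, $P^\bullet$ and $\theta$.
\end{lem}

\begin{proof}
Two choices of $Z$ are dominated by their fibre product over $M$, and $\sqz E$ commutes with flat pullback. So we may fix $Z$.

Two choices $\theta,\theta'$ are homotopic, so $(1-t)\theta+t\theta'$ represents the pairing over $Z\times\A^1$. This gives a normal form over $Z\times\A^1$. Its cone is isotropic. It is also flat over $\A^1$, being smooth over the product of the intrinsic normal cone with $\A^1$. By Lemma \ref{lem:gysin}(1), the classes at $t=0$ and $t=1$ agree.

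Since $Z$ is affine, two choices of $P^\bullet$ are related by a quasi-isomorphism. We can make it surjective by adding complexes $H\xrightarrow{1}H$, in degrees $(-1,0)$ or $(0,1)$, to its source. It then splits, and its kernel is again a sum of such complexes. So it suffices to add one of them to $P^\bullet$, extending $\theta$ by zero. In degrees $(-1,0)$ the normal form does not change. In degrees $(0,1)$, the pair $(E,C)$ becomes $(E\oplus H^*\oplus H,\ C\times H^*)$ with $H^*$ positive, and Lemma \ref{lem:gysin}(3) applies.
\end{proof}

Proposition \ref{prop:iso} and Lemma \ref{lem:indep} together give our main theorem.

\begin{thm}\label{main1}
Let $X$ be a Calabi-Yau fourfold over $k$ with crystalline volume form. The intrinsic normal cone of every moduli space $M$ on $X$ is isotropic. If $M$ is oriented and $\vd$ is even, then $[M]^{\vir}\in A_{\vd/2}(M)$ is well defined.
\end{thm}

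\subsection{A cone that is not isotropic}\label{sec:ex}
Let $p=3$. The elliptic curve $E_1:y^2=x^3-x$ has an automorphism $g(x,y)=(x+1,y)$ of order $3$, which fixes the origin and preserves $dx/y$. Let $E_2$ be an ordinary elliptic curve, and let $\tau$ be translation by a point of order $3$. Consider the hyperelliptic surface
\[
\Sigma=(E_1\times E_2)/\langle(g,\tau)\rangle .
\]
The action is free and preserves the $2$-form. So $\omega_\Sigma$ is trivial and $\chi(\cO_\Sigma)=0$, whence $h^1(\cO_\Sigma)=2$. On the other hand $g-1$ is an isogeny, so $b_1(\Sigma)=2$ and $\Pic\Sigma$ has dimension one.

The complete local ring of $\Pic\Sigma$ at the origin is therefore $k[[u,w]]/\mathfrak a$, with $0\ne\mathfrak a\subset(u,w)^2$. On a general line through the origin, $\mathfrak a$ restricts to $(t^n)$ for some $n$. This gives a line bundle $F$ over $k[t]/t^n$ that does not extend over $k[t]/t^{n+1}$. Let $0\neq\eta\in H^2(\cO_\Sigma)$ be its obstruction.

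On the Calabi-Yau fourfold $X=\Sigma\times\Sigma$, the family $F\boxtimes F$ has obstruction $\oo=\eta\boxtimes1+1\boxtimes\eta$. Then
\[
q(\oo)=2\int(\eta\boxtimes\eta)\,\Omega\ \neq\ 0 .
\]
By Lemma \ref{lem:arc}, the cone of the moduli space $\Pic^0X$ is not isotropic. So the hypothesis on $\Omega$ cannot be removed from Theorem \ref{main1}.

\section{Specialisation and lifting}

Let $p\ge5$, and let $M$ be a moduli space on a Calabi-Yau fourfold $X$ over $W$. We do not assume that $M$ is flat over $W$. Fix a normal form \eqref{eq:normal} over $W$, with cone $C$. It restricts to normal forms for $M_K$ and $M_k$, whose cones we call $C_K$ and $C_k$. The first is the generic fibre of $C$. The second is a closed subscheme of the special fibre $C|_k$, and may be smaller.

\subsection{Specialisation}
We first compare the cones by the usual double deformation argument.

\begin{lem}\label{lem:sp}
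We have $\sigma[C_K]=[C_k]$ in $A_*(C|_k)$.
\end{lem}

\begin{proof}
The quotient map in \eqref{eq:cone} is a torsor under a vector bundle. Pullback along it is an isomorphism on the Chow groups of each fibre, and commutes with $\sigma$. So it suffices to prove that $\sigma[C_{M_K/S_K}]=[C_{M_k/S_k}]$ in $A_*(C_{M/S}|_k)$.

Consider the deformation to the normal cone of $M\subset S$, with parameter $\lambda$. It is flat over $W$, and the divisor $\{\lambda=0\}$ is $C_{M/S}$. Intersections with Cartier divisors commute \cite[Theorem 2.4 and \S20.1]{Ful}, so
\[
\operatorname{div}(p)\cdot[\lambda=0]=\operatorname{div}(\lambda)\cdot[p=0]\quad\text{in }A_*(C_{M/S}|_k).
\]
A principal divisor kills the components that it contains. The left-hand side is therefore $\sigma[C_{M_K/S_K}]$. On the right, the components of $\{p=0\}$ not contained in $\{\lambda=0\}$ form the deformation to the normal cone of $M_k\subset S_k$. So the right-hand side is $[C_{M_k/S_k}]$.
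\end{proof}

\begin{thm}\label{main2}
Suppose that $M$ is oriented, $\vd$ is even, and $\langle\Omega,F\rangle=0$ for all $[F]\in M(k)$. Then
\[
\sigma[M_K]^{\vir}=[M_k]^{\vir}\ \in\ A_{\vd/2}(M_k).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:arc} and Corollary \ref{cor:arc}(2), the whole of $C|_k$ is isotropic. So is $C_K$, by Proposition \ref{prop:iso}. Hence Lemma \ref{lem:sp} gives an equality in the Chow group of the null cone. Apply $\sqz E$, which commutes with $\sigma$ by Lemma \ref{lem:gysin}(1).
\end{proof}

\subsection{Reduced cycle}
Now suppose that
\begin{itemize}
\item the groups $H^j(X,\Omega^i_X)$ are torsion free,
\item all $[F]\in M(k)$ have the same $\ch_2(F)=\gamma\in\Fil^2H^4_{\dR}(X/W)$,
\item $M_k$ is oriented.
\end{itemize}
The Hodge to de Rham spectral sequences of $X$ and $X_k$ degenerate. So $\gamma$ has a well-defined leading term $\bar\gamma\in H^2(X_k,\Omega^2_{X_k})$, which equals $\pm\frac12\tr\At(F)^2$. The symmetric form
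\[
\mathsf B_\gamma(v,w):=q(\iota_v\At,\iota_w\At)=\pm\int\iota_v\iota_w\bar\gamma\cdot\Omega
\]
on $H^1(X_k,T_{X_k})$ is therefore independent of $F$. Let $\rho_\gamma$ be its rank. As in \cite{BKP}, we orient the quotient by its radical, and choose a complement $V$ to the radical.

The universal classes $\iota_v\At(\cF)$ are sections of $h^0(\EE|_{M_k})$. On the affine scheme $Z_k$ they lift to a map $V\otimes\cO\to\ker a^*\subset E$. The form $q$ is non-degenerate on $V\otimes\cO$, so we obtain an orthogonal splitting
\[
E|_{Z_k}=(V\otimes\cO)\oplus E^{\red},
\]
with an induced orientation of $E^{\red}$. By Lemma \ref{lem:arc} and Corollary \ref{cor:arc}(3),
\begin{equation}\label{eq:inred}
C|_k\ \text{ lies set-theoretically in the null cone of }\ E^{\red}.
\end{equation}

If $\vd+\rho_\gamma$ is even, we define the \emph{reduced cycle}
\[
[M_k]^{\red}\ \in\ A_{(\vd+\rho_\gamma)/2}(M_k)
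\]
to be the class whose pullback to $Z_k$ is $\sqz{E^{\red}}[C_k]$. Otherwise we set it to zero. Any two choices of $V$ and of its lift to $\ker a^*$ are joined by a family over $\A^1$. So the proof of Lemma \ref{lem:indep} shows that the class is independent of all choices except the orientations.

\begin{thm}\label{main3}
Under the hypotheses above, suppose that $[M_k]^{\red}\neq0$. Then some $[F_0]\in M(k)$ lifts to a perfect complex on $X_R$, for a discrete valuation ring $R$ finite and flat over $W$. Moreover, $[F_0]$ lifts to $K_0(X)\otimes\Q$. In particular, $\gamma$ is the second Chern character of a class in $K_0(X)\otimes\Q$.
\end{thm}

\begin{proof}
Suppose that the closure of $M_K$ does not meet $M_k$. Then $\sigma[C_K]=0$, so $[C_k]=0$ in $A_*(C|_k)$ by Lemma \ref{lem:sp}. By \eqref{eq:inred}, $[C_k]$ also vanishes in the Chow group of the null cone of $E^{\red}$. This gives $[M_k]^{\red}=0$, a contradiction.

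Hence there is a map $\Spec R\to M$, with $R$ a discrete valuation ring finite and flat over $W$, say of degree $e$. Since $R$ is strictly henselian, this map is represented by an untwisted perfect complex $F$ on $X_R$. Let $F_0$ be its central fibre. The pushforward of $F$ along $X_R\to X$ is perfect. Its restriction to $X_k$ is an iterated extension of $e$ copies of $F_0$. Dividing its class by $e$ gives the required lift.
\end{proof}

\appendix
\section{Crystalline volume forms}\label{app}

Let $X$ be a Calabi-Yau fourfold over $k$. If $(X,\Omega)$ lifts to $W$, then the de Rham class of the lifted form shows that $\Omega$ is crystalline. The following criterion does not involve a lift.

\begin{prop}
The form $\Omega$ is crystalline if and only if the torsion of $H^4(X/W)$ maps to zero in $H^4(X,\cO_X)$. In particular, this holds if $H^4(X/W)$ or $H^4(X,W\cO_X)$ is torsion free.
\end{prop}

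\begin{proof}
Write $H^i=H^i(X/W)$. We have an exact sequence
\[
0\To H^4/p\To H^4_{\dR}(X/k)\To H^5[p]\To0 .
\]
Let $\Theta\subset H^4/p$ be the image of the torsion of $H^4$. It is orthogonal to $H^4/p$, because $H^8=W$ is torsion free. By Poincar\'e duality \cite{Be}, the torsion submodules of $H^4$ and $H^5$ are dual, so $\dim\Theta=\dim H^5[p]$. The pairing on $H^4_{\dR}(X/k)$ is perfect, and therefore $H^4/p=\Theta^\perp$.

Pairing with $\Omega$ is the map $H^4_{\dR}(X/k)\to H^4(X,\cO_X)\cong k$. This proves the first claim. The second follows because $H^4\to H^4(X,\cO_X)$ factors through $H^4(X,W\cO_X)$.
\end{proof}

If $H^3(X,\cO_X)=0$, then $H^4(X,W\cO_X)$ is the Cartier module of the one-dimensional Artin-Mazur formal group of $X$ \cite{AM}. It is free when this group has finite height. So Theorem \ref{main1} applies to all such fourfolds, without any assumption that they lift.

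\end{document}
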